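\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}

\newtheorem{dfn}{Definition}[section]
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\h}{\hbar}
\newcommand{\n}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\io}{\iota}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hK}{\widehat{K}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[Quantization of birational symplectomorphisms]{Quantization of birational symplectomorphisms in the logarithmic Lie algebroid setting}
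\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kontsevich's conjecture that the group of birational symplectomorphisms of an algebraic torus acts on the skew field of fractions of the quantum torus, with the original action as its classical limit. The action exists in every dimension and is defined over $\C(q^{1/2})$. It is an action by automorphisms, whereas the conjecture asks only for an outer action. We deduce it from a general theorem: the function field of a projective log symplectic manifold with $H^1(\mO)=H^2(\mO)=0$ has a canonical quantization by a skew field, which is functorial for birational maps preserving the symplectic form. The proofs combine Fedosov's resolution for the logarithmic tangent Lie algebroid with the minimal model program.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A Poisson structure on a variety $X$ which is tangent to a normal crossing divisor $D$ is a Poisson structure on the Lie algebroid $T_X(-\log D)$. Calaque, Dolgushev and Halbout \cite{CDH} proved the formality theorem for all holomorphic Lie algebroids. At the end of their paper they proposed to relate the resulting deformations to Kontsevich's quantization of algebraic varieties \cite{K1}. The aim of \cite{K1} is to get beyond formal series of differential operators. A suitable compactification singles out, inside the $\h$-adically complete algebra, a subalgebra of finite type, and so a skew field which is the function field of a noncommutative variety. One then has to ask whether this skew field depends on the compactification.

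The question is already open for the torus $(\C^\times)^{2n}$ with the form
\begin{equation}\label{standard}
\om=\sum_{i=1}^n \frac{dx_i}{x_i}\wedge\frac{dx_{n+i}}{x_{n+i}}\,,
\end{equation}
whose quantization is the algebra of $q$-commuting Laurent polynomials. Kontsevich \cite{K2} conjectured that there is a homomorphism from the group of all birational transformations preserving $\om$ to the group of outer automorphisms of the skew field of fractions of this algebra, and that its limit at $q=1$ is the identity. This is the multiplicative and birational counterpart of the conjecture of Belov-Kanel and Kontsevich on the Weyl algebra \cite{BK}, for which see also \cite{Do}. It is easy to lift a birational symplectomorphism to a formal series in $\h=\log q$. The difficulty is to find a lift which is a noncommutative rational function, and to do this compatibly with composition.

Such lifts are known for monomial maps and for cluster mutations \cite{BZ}, \cite{FG}. For $n=1$ these maps and the translations generate the whole group, as conjectured by Usnich \cite{U} and proved by Blanc \cite{Bl}. In that dimension there is also a developed birational theory of noncommutative surfaces \cite{VdB}, \cite{Ra}. For $n\ge2$ we know of no set of generators, and of no construction which lifts a general element of the group.

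We prove the conjecture for all $n$, with automorphisms in place of outer automorphisms, and for every translation invariant symplectic form. More generally, we show that the quantized function field of a projective log symplectic manifold with $H^1(\mO)=H^2(\mO)=0$ depends only on the classical function field and the form. No generators of the group are needed. We join two compactifications by a chain of singular models provided by the minimal model program, and we quantize all line bundles on the smooth part of each model. Two consecutive models map to a common base, which is Cohen--Macaulay. Removing a subset of codimension three from this base does not change $H^1(\mO)$, so the comparison takes place in codimension two, where only ordinary blow-ups occur.

Several ingredients are borrowed. Fedosov's construction \cite{F} was extended to symplectic Lie algebroids by Nest and Tsygan \cite{NT}. The idea that the canonical quantization is an algebroid goes back to Kashiwara, see \cite{K1}, \cite{PS}. The use of $H^1(\mO)=H^2(\mO)=0$ to quantize line bundles, and of Namikawa's theorem \cite{Na} to discard singularities, is familiar from the theory of symplectic resolutions and terminalizations \cite{BeK}, \cite{BPW}, \cite{Lo}. Our chains of models are built as in \cite{Ka}, \cite{CK}, and the description of mutations by blow-ups is that of \cite{GHK}.

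Here is the plan of the paper. Section 1 introduces the Fedosov algebroid of a log symplectic manifold and quantized line bundles, and treats a single blow-up. In section 2 we define the quantized function field and state the two main results (theorems \ref{thm:A} and \ref{thm:B}). Section 3 contains the birational geometry. In section 4 we prove birational invariance. In section 5 we turn to tori and show that the lifts depend rationally on $q^{1/2}$. The last section discusses other ground fields and the limits of the method.

\subsection*{Notations}
Varieties are defined over $\C$ and have dimension $d=2n$. Sheaves are taken in the Zariski topology. ``Snc'' stands for ``simple normal crossing''. For the terms klt, dlt and terminal we follow \cite{KM}. A \emph{divisor of a function field} $K$ is a prime divisor on some normal variety with function field $K$. We identify it with its valuation $v$ and write $\mO_v$ for its local ring. The sheaf $\mO(G)$ of a divisor $G$ is regarded as a subsheaf of $K$.

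\section{Algebraic structures associated with a log symplectic form}

\subsection{Log symplectic manifolds}

\begin{dfn}
A \emph{log symplectic manifold} is a smooth variety $X$ with an snc divisor $D$ and a closed form $\om\in\Gamma(X,\Omega^2_X(\log D))$ which is nondegenerate on the Lie algebroid $E=T_X(-\log D)$.
\end{dfn}

We call $D$ the \emph{boundary}. It is the polar divisor of $\om^n$. The inverse of $\om$ defines a Poisson bracket on $\mO_X$. Locally, $E$ is spanned over $\mO_X$ by the vector fields $\{g,\cdot\}$ and $\{\log y,\cdot\}$, where $g$ is a regular function and $y$ is an equation of a component of $D$.

\medskip
\noindent{\bf Examples.} 1. A smooth toric variety with a translation invariant symplectic form on its open torus.

2. A smooth surface with an snc anticanonical divisor, or a product of such surfaces.

\subsection{The Fedosov algebroid}

By a \emph{connection} we mean a torsion free $E$-connection on $E$ which preserves $\om$. Connections exist on every affine open subset.

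Give $E^\vee$ degree $1$ and $\h$ degree $2$. Let $\cW$ be the completion, with respect to the degree, of the part of $S(E^\vee)[\h^{\pm1}]$ of nonnegative degree. It carries the fiberwise Moyal product $\circ$. On $E$-forms with values in $\cW$ we have the Koszul differential $\delta$ and its standard homotopy $\kappa$, which raises the degree by one. We identify $\mathfrak{sp}(E)$ with $S^2(E^\vee)$, acting on $\cW$ by $\h^{-1}$ times the commutator. Let $\n$ be a connection with curvature $R$. By Fedosov's theorem \cite[chapter 5]{F}, \cite{NT} there is a unique $\cW$-valued $E$-$1$-form $r$ of degree $\ge3$ such that
\begin{equation}\label{fed}
\delta r=R+\n r+\h^{-1}r\circ r\,,\qquad \kappa r=0\,.
\end{equation}

Let $\n_1$ and $\n_2=\n_1+\h^{-1}[\Gamma,\cdot]$ be two connections. For $s\in\cW$ put
\[
D_{21}s=\n_1s-\delta s+\h^{-1}\big((\Gamma+r_2)\circ s-s\circ r_1\big)\,.
\]
We have $\delta\Gamma=0$ and $R_2=R_1+\n_1\Gamma+\h^{-1}\Gamma\circ\Gamma$. Together with (\ref{fed}) this gives $D_{21}^2=0$. As usual, the iteration of
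\[
s=f+\kappa\,(D_{21}+\delta)s\,,\qquad f\in\mO_X[[\h]]\,,
\]
identifies $\mO_X[[\h]]$ with the sheaf of $D_{21}$-flat sections. Denote this sheaf by $\Hom(\n_1,\n_2)$. The product of a $D_{32}$-flat section and a $D_{21}$-flat section is $D_{31}$-flat. So the connections on an open set are the objects of a category, which we call the \emph{Fedosov algebroid}. The following properties are read off from the iterations.

\begin{enumerate}
\item[(F1)] Composition has the form $f\star g=fg+\sum_{k\ge1}\h^kB_k(f,g)$, where the $B_k$ are $E$-bidifferential operators. A morphism is invertible if its reduction modulo $\h$ is. For endomorphisms of one object, $f\star g-g\star f\equiv\h\{f,g\}$ modulo $\h^2$.
\item[(F2)] The construction commutes with \'etale maps preserving $\om$.
\item[(F3)] Suppose that $E$ has a frame of commuting vector fields in which $\om$ is constant. Then the coefficients of the $B_k$ in this frame are polynomials in the Christoffel symbols of the three connections and in their $E$-derivatives. When these symbols vanish, $\star$ is the Moyal product.
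\end{enumerate}

\subsection{Quantized line bundles}

\begin{dfn}
A \emph{quantization} $\cL$ of a line bundle $L$ consists of an affine cover $(V_a)$ with trivializations of $L$, connections $\n_a$ on $V_a$, and morphisms $u_{ab}\in\Hom(\n_b,\n_a)$ over $V_a\cap V_b$. We require that $u_{ab}\star u_{bc}=u_{ac}$ and that the $u_{ab}$ reduce modulo $\h$ to the transition functions of $L$.
\end{dfn}

A morphism $\cL\to\cL'$ is a collection of local morphisms, on a common refinement of the covers, which intertwine the two cocycles. Its reduction is a morphism $L\to L'$. An \emph{equivalence} is a morphism whose reduction is the identity. Quantizations modulo $\h^k$ are defined in the same way.

\begin{lem}\label{lem:def}
\begin{enumerate}
\item The obstruction to extending a quantization modulo $\h^k$ to one modulo $\h^{k+1}$ is a class in $H^2(X,\mO)$, compatible with \'etale pullback.
\item If $H^1(X,\mO)=0$, any two quantizations of $L$ are equivalent, and the same holds modulo $\h^k$. If $H^0(X,\mO)=\C$, all endomorphisms of a quantization are scalars.
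\item Put $H^i=H^i(X,L^{-1}\otimes L')$. The space $\Hom_X(\cL,\cL')/\h$ embeds in $H^0$, and equals $H^0$ if $H^1=0$. If $H^0$ and $H^1$ have finite dimensions $h^0$ and $h^1$, then $\Hom_X(\cL,\cL')$ is a free $\C[[\h]]$-module whose rank lies between $h^0-h^1$ and $h^0$.
\item If $H^1=0$ and $U\subset X$ is a dense open subset with $H^0(U,L^{-1}\otimes L')=H^0$, then $\Hom_X(\cL,\cL')=\Hom_U(\cL,\cL')$.
\end{enumerate}
\end{lem}
\begin{proof}
Lift the $u_{ab}$ arbitrarily. The coefficient of $\h^k$ in the failure of the cocycle identity is a \v Cech $2$-cocycle with values in $\mO$. Two extensions differ by a $1$-cocycle. This gives (1) and the first part of (2).

The \v Cech complex of the sheaf of morphisms is $C^\bullet[[\h]]$, where $C^\bullet$ is the \v Cech complex of $L^{-1}\otimes L'$, with the differential perturbed by terms divisible by $\h$. By the homological perturbation lemma, $\Hom_X(\cL,\cL')$ is the kernel of a $\C[[\h]]$-linear map $H^0[[\h]]\to H^1[[\h]]$. This gives (3) and the rest of (2).

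In (4), restriction is injective. By (3) it is surjective modulo $\h$, hence surjective.
\end{proof}

Let $v$ be a component of $D$, with local equation $y$. Since $E$-differential operators preserve each $y^j\mO_X$, $j\in\Z$, we have
\begin{equation}\label{orders}
y^i\mO_X[[\h]]\star y^j\mO_X[[\h]]\subset y^{i+j}\mO_X[[\h]]\,.
\end{equation}
So a morphism $s$ with rational coefficients has a well defined \emph{order} $\ord_v(s)$, the infimum of the orders of its coefficients along $v$. It may equal $-\infty$.

Let $B$ be a divisor supported on $D$, with local equations $y_a$. By (\ref{orders}) the cocycle $y_a\star u_{ab}\star y_b^{-1}$ is regular, where the inverse is taken with respect to $\star$. It defines a quantization $\cL(B)$ of $L(B)$. The $y_a$ define an isomorphism
\begin{equation}\label{iota}
\io:\cL\to\cL(B)\quad\text{over }X\setminus D\,,\qquad \ord_v(\io\, s)=\ord_v(s)+\ord_v(B)\,.
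\end{equation}

\subsection{Blow-ups}

\begin{prop}\label{prop:blow}
Let $f:X'\to X$ be the blow-up of a smooth connected subvariety $C$ of codimension two. Assume that $(X,\om)$ and $(X',f^*\om)$ are both log symplectic. Let $G'$ be a divisor on $X'$ and let $\cL$ be a quantization of $\mO(f_*G')$. Then $\mO(G')$ has a quantization which is equivalent to $\cL$ over $X\setminus C$.
\end{prop}
\begin{proof}
Let $F$ be the exceptional divisor. We have $C\subset D$, for otherwise $f^*\om^n$ would vanish along $F$.

Suppose first that $X$ is affine, that $f_*G'$ and the components of $D$ are principal, and that $\cL$ is given by a single connection $\n$. We may then take $G'=jF$. We have
\[
H^1(X',\mO)=H^2(X',\mO)=H^1(X',\mO(F))=0\,.
\]
By lemma \ref{lem:def}, each $\mO(jF)$ has a quantization $\cM_j$, and the inclusion of $\mO(jF)$ in $\mO((j+1)F)$ lifts to a morphism $\cM_j\to\cM_{j+1}$. So all the $\cM_j$ are equivalent over $X\setminus C$. It is enough to show that $\cM=\cM_0$ is equivalent to $\n$ there.

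Every $g\in\mO(X)$ lifts to an endomorphism of $\cM$. Let $y$ be an equation of a component of $D$, and let $B$ be the strict transform of this component. Then $\mO(-B)$ is isomorphic to $\mO$ or to $\mO(F)$, so $y$ lifts to a morphism $\cM\to\cM(-B)$. In other words, $y$ lifts to an endomorphism of $\cM$ which has positive order along $B$.

Over $X\setminus C$ we can describe $\cM$ by a cocycle $u_{ab}$ of automorphisms of $\n$. Suppose that $u_{ab}\equiv1+\h^k\ell_{ab}$ modulo $\h^{k+1}$, with $k\ge1$. The $\ell_{ab}$ define a class $\ell\in H^1(X\setminus C,\mO)$. If $(g_a)$ is a lift of $g$, then
\[
g_a=u_{ab}\star g_b\star u_{ab}^{-1}\equiv g_b+\h^{k+1}\{\ell_{ab},g\}\pmod{\h^{k+2}}\,.
\]
Comparing the coefficients of $\h^{k+1}$, we see that $\{g,\ell\}=0$. For $g=y$ all coefficients of the $g_a$ can be taken divisible by $y$, so we also get $\{\log y,\ell\}=0$. Hence $\ell$ is killed by every section of $E$.

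The module $H^1(X\setminus C,\mO)=H^2_C(X,\mO)$ is filtered by locally free $\mO(C)$-modules, so it embeds in its stalk at the generic point of $C$. At this point choose \'etale coordinates $y,t,\dots$ such that $C=\{y=t=0\}$ and $D$ is $\{y=0\}$ or $\{yt=0\}$. Then $y\,\partial/\partial y$ is a section of $E$. Filter the stalk by the order $i\ge1$ of the pole in $y$. On the $i$-th graded piece $y\,\partial/\partial y$ acts by $-i$, so it is injective. Therefore $\ell=0$. We can thus change the local trivializations by terms of order $\h^k$ and replace $k$ by $k+1$. These changes converge $\h$-adically to an equivalence between $\cM$ and $\n$.

In general, cover $X$ by small affine open sets $V_a$. We have found quantizations of $\mO(G')$ over the $f^{-1}(V_a)$, with equivalences to $\cL$ outside $F$. The resulting transition maps are defined over $(V_a\cap V_b)\setminus C$. They extend to $f^{-1}(V_a\cap V_b)$ by lemma \ref{lem:def}(4).
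\end{proof}

\section{The quantization theorems for function fields}

\subsection{The quantized function field}\label{sub:Q}

Let $X$ be a projective log symplectic manifold with function field $K$, and assume that
\begin{equation}\label{vanish}
H^1(X,\mO_X)=H^2(X,\mO_X)=0\,.
\end{equation}
This holds, for instance, if $X$ is rationally connected. By lemma \ref{lem:def} every line bundle has a quantization, unique up to an equivalence which is itself unique up to a scalar. Let $\one$ be the quantization of $\mO_X$.

A \emph{generic morphism} between two quantizations is a morphism with coefficients in $K$, that is, an element of $K[[\h]]$ in local trivializations. It is \emph{regular} at a divisor $v$ of $X$ if it lies in $\mO_v[[\h]]$ in trivializations near $v$. The generic morphisms which are regular at all divisors of $X$ are the morphisms over $X$. A nonzero generic morphism becomes invertible after inverting $\h$.

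Let $\hK_X$ be the algebra of generic endomorphisms of $\one$. It is a formal deformation of $K$. Since scalars act trivially by conjugation, it is defined up to a canonical isomorphism.

\begin{dfn}\label{dfn:Q}
The \emph{quantized function field} $Q_X\subset\hK_X[\h^{-1}]$ is the set of all fractions $b^{-1}a$, where $\cL$ is a quantized line bundle, $a,b\in\Hom_X(\one,\cL)$ and $b\neq0$.
\end{dfn}

\subsection{The main results}

\begin{thm}\label{thm:A}
Let $X$ be a projective log symplectic manifold satisfying \textup{(\ref{vanish})}. Then $Q_X$ is a skew field over $\C((\h))$, and $Q_X\cap\hK_X$ maps onto $K$.

Every birational map $\varphi:X\dashrightarrow X'$ of such manifolds with $\varphi^*\om'=\om$ determines an isomorphism of $\C[[\h]]$-algebras
\[
\widehat\varphi:\hK_{X'}\to\hK_X
\]
which reduces to $\varphi^*$ modulo $\h$ and maps $Q_{X'}$ onto $Q_X$. These isomorphisms satisfy $\widehat{\psi\circ\varphi}=\widehat\varphi\circ\widehat\psi$.
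\end{thm}

Now let $\la$ be a nondegenerate skew-symmetric complex $d\times d$ matrix. Consider the field $K=\C(x_1,\dots,x_d)$ with the bracket $\{x_i,x_j\}=\la_{ij}x_ix_j$. We identify the group of birational symplectomorphisms of the torus with the group $\Aut(K,\la)$ of Poisson automorphisms of $K$ over $\C$. Let $\kk\subset\C((\h))$ be the field generated over $\C$ by the series $t_{ij}=e^{\h\la_{ij}/2}$. The \emph{quantum torus} is the $\kk$-algebra with basis $[x^m]$, $m\in\Z^d$, and product
\begin{equation}\label{qtorus}
[x^m]\,[x^{m'}]=e^{\h\la(m,m')/2}\,[x^{m+m'}]\,.
\end{equation}
Let $F_\la$ be its skew field of fractions. Let $F^0_\la\subset F_\la$ be the ring of the $\h$-adic valuation. Its residue field is $K$.

\begin{thm}\label{thm:B}
There is a group homomorphism
\[
\sigma:\Aut(K,\la)\to\Aut_\kk(F_\la)
\]
such that, for every $\varphi$, the automorphism $\sigma_\varphi$ preserves $F^0_\la$ and induces $\varphi$ on $K$.
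\end{thm}

For the form (\ref{standard}) we have $\kk=\C(q^{1/2})$ with $q=e^\h$, and the map $F^0_\la\to K$ is the evaluation at $q^{1/2}=1$. So we obtain the conjecture of \cite{K2} in a stronger form.

\begin{cor}
For every $n$, the group of birational symplectomorphisms of $(\C^\times)^{2n}$ acts by $\C(q^{1/2})$-linear automorphisms on the skew field of fractions of the quantum torus. The limit of this action at $q^{1/2}=1$ exists and is the tautological action on rational functions. $\Box$
\end{cor}

\noindent{\bf Remark.} On a cluster mutation $\sigma$ is given by the usual quantum exchange relation, see (\ref{mutation}).

\medskip
Theorem \ref{thm:A} is proved in the next two sections, and theorem \ref{thm:B} in section 5.

\section{Birational models}

In this section and the next, $(K,\om)$ is the function field of a projective log symplectic manifold satisfying (\ref{vanish}), together with its form.

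\subsection{Admissible divisors}

Logarithmic forms pull back to logarithmic forms. So $\om$ has at most a logarithmic pole along every divisor $v$ of $K$, and
\[
a(v):=1+\ord_v(\om^n)\ge0\,.
\]
We call $v$ \emph{admissible} if either $a(v)=0$, or $a(v)=1$ and $\om$ has no pole along $v$. Equivalently, $\om$ is log symplectic at the generic point of $v$.

\begin{dfn}
A \emph{model} is a normal projective variety $X$ with function field $K$ and rational singularities, all of whose prime divisors are admissible. Its boundary $D_X$ is the sum of the prime divisors with $a(v)=0$. The model is \emph{good} if $X$ is $\Q$-factorial, $(X,D_X)$ is dlt and $X\setminus D_X$ is terminal.
\end{dfn}

Take $K_X=\dv(\om^n)$ as canonical divisor. Then $K_X+D_X=0$, and $a(v)$ is the log discrepancy of $v$ for the pair $(X,D_X)$. In particular this pair is log canonical. Since the singularities are rational, $X$ is Cohen--Macaulay and satisfies (\ref{vanish}). The open set $X^s$ where $(X,D_X)$ is snc is a log symplectic manifold. Every projective log symplectic manifold with function field $(K,\om)$ is a good model.

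We write $X'\ge X$ if every divisor of $X$ is a divisor of $X'$. This does not require the birational map $X'\dashrightarrow X$ to be a morphism.

\begin{lem}\label{lem:good}
For every model $X$ there are a good model $Y$ and a birational morphism $Y\to X$.
\end{lem}
\begin{proof}
A $\Q$-factorial dlt modification of $(X,D_X)$ extracts only divisors with $a(v)=0$ \cite[theorem 1.34]{Ko}. So we may assume that $X$ is $\Q$-factorial and $(X,D_X)$ is dlt. Then $X$ is klt and $X\setminus D_X$ is canonical.

There are finitely many exceptional divisors with $a(v)=1$ whose centers meet $X\setminus D_X$. They are admissible, because a regular form on the smooth locus of a klt variety stays regular on a resolution \cite[theorem 1.4]{GKKP}. By \cite[corollary 1.4.3]{BCHM} there is a projective birational morphism $f:Y\to X$, with $Y$ $\Q$-factorial, which extracts exactly these divisors.

As $X$ is $\Q$-factorial, the exceptional locus of $f$ is the union of these divisors. So $f$ is an isomorphism over the smooth locus of $X$, and $(Y,D_Y)$ is dlt. No extracted divisor has its center in $D_X$, so $D_Y=f^*D_X$. Hence $Y\setminus D_Y=f^{-1}(X\setminus D_X)$, which is terminal.
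\end{proof}

\subsection{Chains of models}

\begin{prop}\label{prop:chain}
Any two models $X$, $X'$ are joined by birational morphisms of models
\begin{equation}\label{chain}
X=Z_0\leftarrow Y_1\to Z_1\leftarrow Y_2\to\cdots\leftarrow Y_r\to Z_r=X'\,,
\end{equation}
where the $Y_i$ are good, and all terms other than the two ends are $\ge X$ and $\ge X'$.
\end{prop}
\begin{proof}
Let $W$ be a smooth projective variety dominating $X$ and $X'$. Let $D_W$ be the sum of its divisors with $a(v)=0$. Let $B$ be the sum of its divisors with $a(v)\ge1$ which are exceptional over both $X$ and $X'$. We choose $W$ so that $D_W+B$ is snc. The pair $(W,\Delta)$ with $\Delta=D_W+\frac12B$ is dlt, and
\[
K_W+\Delta=F:=\sum_{v\subset B}\big(a(v)-\tfrac12\big)\,v\,.
\]
The divisor $F$ is effective, has support $B$, and is exceptional over $X$. By \cite[theorem 1.8]{Bi}, a minimal model program for $K_W+\Delta$ over $X$ with scaling of an ample divisor ends with a $\Q$-factorial dlt pair on which $F$ becomes zero. Call it $(Y,D_Y)$. In the same way we obtain $(Y',D_{Y'})$ over $X'$.

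Every contracted curve is $F$-negative, so both programs are isomorphisms over $U=W\setminus B$. Thus $U$ is open in $Y$ and in $Y'$, with complements of codimension $\ge2$. Every divisor of $U$ has $a(v)=0$ or is a divisor of $X$ or $X'$. So $Y$ and $Y'$ are models, and both are $\ge X$ and $\ge X'$. For any $v$, the log discrepancy of $(W,\Delta)$ at $v$ is $a(v)-v(F)$, which is nonnegative. Hence $a(v)=0$ implies $v(F)=0$. It follows that every log canonical center of $Y$ or $Y'$ meets $U$.

It remains to join $Y$ to $Y'$. We identify divisors on $Y$ with their strict transforms on $Y'$. Let $A$ be ample on $Y$. Choose $H$ such that $H$ and $H-A$ are ample on $Y'$. A general effective $\Q$-divisor $M\sim_\Q H-A$ contains no log canonical center of $Y'$, and therefore none of $Y$. So $(Y,D_Y+\epsilon M)$ is dlt for small rational $\epsilon>0$. By \cite[proposition 2.43]{KM} there is a big divisor $\Theta\sim_\Q D_Y+\epsilon M+\epsilon A$ such that $(Y,\Theta)$ is klt. We have $K_Y+\Theta\sim_\Q\epsilon H$.

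By \cite[corollary 1.4.2]{BCHM}, a minimal model program for $K_Y+\Theta$ with scaling terminates. A multiple of $H$ is big and has no fixed divisor, so every step is a flip. On the last variety $H$ is nef, hence semiample by the base point free theorem, and it defines a birational morphism to $Y'$. The varieties in this sequence and the bases of the flips have rational singularities, and they have the same divisors as $Y$. So they are models.

This gives a diagram of the shape (\ref{chain}). By lemma \ref{lem:good} we may replace each $Y_i$ by a good model above it.
\end{proof}

\subsection{Singularities in codimension three}

The obstructions to quantization lie in $H^2(\mO)$, and they can be supported at points of codimension three. The next result will rule this out.

\begin{prop}\label{prop:sing}
Let $X$ be a good model. Then $X\setminus X^s$ has codimension $\ge3$. Every point $\eta\in X$ of codimension three has an affine neighborhood $V$ with a finite surjective map $\widetilde V\to V$, \'etale over $V\cap X^s$, such that $\widetilde V$ is a log symplectic manifold for the pullback of $\om$.
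\end{prop}
\begin{proof}
The variety $X\setminus D_X$ has terminal symplectic singularities. By Namikawa's theorem \cite{Na} its singular locus has codimension $\ge4$. So only points of the boundary need attention.

We use the following fact twice. A dlt pair with reduced boundary and Cartier log canonical divisor is snc at every codimension two point of its boundary. Indeed, otherwise it has a cyclic quotient singularity of some order $l>1$ there. The different then has the coefficient $1-1/l$, which is not an integer \cite[sections 3.3 and 4.1]{Ko}. This fact proves the first assertion.

Let $\eta$ lie on a component $D_1$ of $D_X$. Let $\widetilde V\to V$ be the cyclic cover on which $D_1$ becomes principal. It is \'etale over $V\cap X^s$, so $\widetilde V$ is smooth in codimension two. With the preimage $\widetilde D$ of the boundary it forms a dlt pair \cite[proposition 5.20]{KM}. The preimage $S=\{y=0\}$ of $D_1$ is normal. By adjunction, $(S,(\widetilde D-S)|_S)$ is dlt and has a Cartier log canonical divisor. Let $\tilde\eta$ be a point over $\eta$. It has codimension two in $S$. It suffices to show that the pair on $S$ is snc at $\tilde\eta$. Since $S$ is a Cartier divisor, $(\widetilde V,\widetilde D)$ will then be snc at $\tilde\eta$, and we can shrink $V$.

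If another boundary component passes through $\tilde\eta$, we apply the fact above. Otherwise $S$ has at worst a Du Val singularity at $\tilde\eta$. Suppose that it is singular there. We work analytically near a general closed point $p$ of the closure of $\tilde\eta$. There $S$ is the product of a Du Val singularity and a polydisc.

The residue of $\om$ is a closed holomorphic $1$-form on the smooth locus of $S$, whose local fundamental group is finite. So it equals $dt$ for a function $t$, which extends to $S$ by normality. Extend $t$ to $\widetilde V$, with $t(p)=0$. Then
\[
\om=\frac{dy}{y}\wedge dt+\om_0\,,
\]
where $\om_0$ is holomorphic on the smooth locus of $\widetilde V$. The vector field $\xi=\{\log y,\cdot\}$ extends to $\widetilde V$ by normality. It satisfies $\xi(y)=0$, and $\xi(t)=\pm1$ on $S$. A holomorphic vector field on a complex space has a local flow \cite{Ro}. The flow of $\xi/\xi(t)$ identifies $\widetilde V$ with the product of $V_0=\{t=0\}$ and a disc with coordinate $t$, in such a way that $y$ is a function on $V_0$.

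Let $V^+$ be the product of $V_0$ and a disc with coordinate $w$. Define $\psi:V^+\to\widetilde V$ by $t=yw$. On the smooth locus of $V^+$ the form
\[
\psi^*\om=dy\wedge dw+\psi^*\om_0
\]
is holomorphic. It is also nondegenerate, because the Jacobian $y$ of $\psi$ cancels the pole of $\om^n$. So it defines a Poisson bracket on the normal space $V^+$. The function
\[
\{y,w\}=\psi^*\big(\{y,t\}/y\big)=\psi^*\xi(t)
\]
is a unit. Hence the Hamiltonian flow of $w$ identifies $V^+$, near $(p,0)$, with the product of its hypersurface $\{y=0\}$ and a disc. This hypersurface is isomorphic to $S$, and $V^+$ is isomorphic to $\widetilde V$. So $\widetilde V$ is singular in codimension two, which is a contradiction.
\end{proof}

\section{Proof of birational invariance}

\subsection{Quantized line bundles on good models}

\begin{prop}\label{prop:exist}
Let $X$ be a good model. Every line bundle on $X^s$ has a quantization. It is unique up to equivalence, and its endomorphisms over any open subset whose complement in $X$ has codimension $\ge2$ are scalars.
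\end{prop}
\begin{proof}
Put $B=X\setminus X^s$. Since $X$ is Cohen--Macaulay and $B$ has codimension $\ge3$, we have $H^1(X^s,\mO)=H^1(X,\mO)=0$. Regular functions on an open subset as in the statement are constant. So only existence remains to be proved.

Take a quantization modulo $\h^k$, with obstruction $o\in H^2(X^s,\mO)$. As $H^2(X,\mO)=0$, this group embeds in $H^3_B(X,\mO)$. By the Cohen--Macaulay property, the latter group embeds in the sum of the local cohomology groups $H^3_\eta(\mO)$ over the points $\eta\in B$ of codimension three. So it is enough to show that $o$ vanishes on $V\cap X^s$, where $V$ is as in proposition \ref{prop:sing}.

Let $\widetilde V^s$ be the preimage of $V\cap X^s$. It is the complement of a subset of codimension $\ge3$ in the smooth affine variety $\widetilde V$. The pullback of the line bundle extends to $\widetilde V$ and has a quantization there. Since $H^1(\widetilde V^s,\mO)=0$, this quantization agrees modulo $\h^k$ with the pullback of the given one. So the pullback of $o$ is zero. By the trace map, pullback along a finite \'etale cover is injective on $H^2(\mO)$.
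\end{proof}

A \emph{system of multiplicities} is an integer valued function $G$ on the set of admissible divisors which has finite support on one model, and hence on every model. It defines a divisor $G_X$ on each model $X$. A Cartier divisor on a model defines such a system by pullback. For a good model $X$, let $\cL_X(G)$ be the quantization of $\mO(G_X)$ on $X^s$, and put
\[
\Hom_X(G,G')=\Hom_{X^s}(\cL_X(G),\cL_X(G'))\,.
\]
We define $\hK_X$ and $Q_X$ as in subsection \ref{sub:Q}, using $X^s$ and $\one=\cL_X(0)$.

\begin{lem}\label{lem:ore}
For a good model $X$ the set $Q_X$ is a skew field, and $Q_X\cap\hK_X$ maps onto $K$. If $N$ is a nef and big Cartier divisor on $X$, every element of $Q_X$ has the form $b^{-1}a$ with $a,b\in\Hom_X(0,mN)$, for all large $m$.
\end{lem}
\begin{proof}
The variety $X$ is klt and $\Q$-factorial, so the sheaves $\mO(mN-G_X)$ are Cohen--Macaulay \cite[corollary 5.25]{KM}. Their $H^0$ and $H^1$ on $X^s$ are therefore the same as on $X$. As $N$ is nef, $h^1=O(m^{d-1})$ and $h^0=(N^d)\,m^d/d!+O(m^{d-1})$ \cite[theorem 1.4.40 and corollary 1.4.41]{La}. By lemma \ref{lem:def}(3),
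\[
\operatorname{rank}\Hom_X(G,mN)=(N^d)\,m^d/d!+O(m^{d-1})\,,\qquad (N^d)>0\,.
\]
In particular, for large $m$ there is a nonzero $c\in\Hom_X(G,mN)$. The identity $b^{-1}a=(cb)^{-1}(ca)$ gives the last assertion.

Let $a\in\Hom_X(0,G)$ and $a'\in\Hom_X(0,G')$ be nonzero. For large $m$, each of the submodules $\Hom_X(G,mN)\,a$ and $\Hom_X(G',mN)\,a'$ has more than half the rank of $\Hom_X(0,mN)$. So $ca=c'a'$ for some nonzero $c$, $c'$. This Ore condition shows that sums and products of fractions are fractions.

Finally, every element of $K$ is a ratio of two sections of an ample line bundle with $H^1=0$, and both sections lift.
\end{proof}

\subsection{Two models over a common base}

By a \emph{generic equivalence} we mean a generic morphism whose reduction modulo $\h$ is the identity of $K$.

\begin{prop}\label{prop:link}
Let $Y_1\to Z\leftarrow Y_2$ be birational morphisms of models, with $Y_1$ and $Y_2$ good. For every system $G$ there is a generic equivalence $\cL_{Y_1}(G)\to\cL_{Y_2}(G)$ which is regular and invertible at all divisors of $Z$. For $G=0$, conjugation by it maps $Q_{Y_1}$ onto $Q_{Y_2}$.
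\end{prop}
\begin{proof}
There are finitely many points $z\in Z$ of codimension two over which one of the two morphisms is not an isomorphism. Over the local ring of such a point, $Y_1$ and $Y_2$ become regular two-dimensional schemes with snc boundaries. Each is obtained from the minimal resolution by blowing up a finite set of points, some of them infinitely near \cite{Li}. Blow up the union of the two sets. The result is obtained from either $Y_i$ by successive blow-ups of points. Every divisor that appears is a divisor of $Y_1$ or of $Y_2$, so it is admissible. The boundary stays snc, since it lies in the total transform of the previous boundary.

We now spread this out. There are an open set $Z^\circ\subset Z$, with complement of codimension $\ge3$, and a proper birational morphism $V\to Z^\circ$, with the following properties. The preimage $Y_i^\circ$ of $Z^\circ$ lies in $Y_i^s$. The variety $V$ is obtained from each $Y^\circ_i$ by a sequence of blow-ups of smooth centers of codimension two. All varieties in these sequences are log symplectic.

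By proposition \ref{prop:blow}, both $\cL_{Y_1}(G)$ and $\cL_{Y_2}(G)$ lift to quantizations of the line bundle defined by $G$ on $V$. Since $Z$ has rational singularities and is Cohen--Macaulay,
\[
H^1(V,\mO)=H^1(Z^\circ,\mO)=H^1(Z,\mO)=0\,.
\]
So the two lifts are equivalent. Let $U\subset Z^\circ$ be the open set over which $V\to Z^\circ$ is an isomorphism. Its complement in $Z$ has codimension $\ge2$. Restriction to $U$ gives the required equivalence.

Let $N$ be an ample Cartier divisor on $Z$. For large $m$ we have
\[
H^1(Y_i^s,\mO(mN))=H^1(Y_i,\mO(mN))=H^1(Z,\mO(mN))=0\,,
\]
and $\mO(mN)$ has the same sections on $Y_i^s$ and on $U$. By lemma \ref{lem:def}(4), both modules $\Hom_{Y_i}(0,mN)$ coincide with the module of morphisms over $U$. The pullback of $N$ to $Y_i$ is nef and big, so lemma \ref{lem:ore} gives $Q_{Y_1}=Q_{Y_2}$.
\end{proof}

\subsection{End of the proof of theorem \ref{thm:A}}\label{sub:end}

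Let $X'\ge X$ be good models, and choose a chain (\ref{chain}). Apply proposition \ref{prop:link} to
\[
X\to Z_0\leftarrow Y_1\,,\qquad Y_i\to Z_i\leftarrow Y_{i+1}\,,\qquad Y_r\to Z_r\leftarrow X'\,.
\]
Every $Z_i$ is $\ge X$. So the composite is a generic equivalence
\[
c_{X'X}:\cL_X(G)\to\cL_{X'}(G)
\]
which is regular and invertible at all divisors of $X$. For $G=0$ it carries $Q_X$ onto $Q_{X'}$.

Two generic equivalences with this regularity property differ by an automorphism of $\cL_X(G)$, that is, by a scalar. So, up to scalars, $c_{X'X}$ does not depend on any choice, and $c_{X''X'}\,c_{X'X}=c_{X''X}$ whenever $X''\ge X'\ge X$. The induced isomorphisms $\hK_X\to\hK_{X'}$ are therefore canonical and transitive.

By proposition \ref{prop:chain} any two good models have a common upper bound for $\ge$. Hence all the pairs $(\hK_X,Q_X)$ are canonically identified with a single pair $(\hK,Q)$, their direct limit. By (F2), every step of this construction is intrinsic to $(K,\om)$. An isomorphism $(K',\om')\to(K,\om)$ thus induces an isomorphism $(\hK',Q')\to(\hK,Q)$ by transport of structure. It reduces to the given map modulo $\h$, and it is compatible with composition. Together with lemma \ref{lem:ore}, this proves theorem \ref{thm:A}. $\Box$

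\medskip
\noindent{\bf Remark.} The proof also identifies, up to scalars, the spaces of generic morphisms $\cL_X(G)\to\cL_X(G')$ for all good models $X$. Regularity at a divisor $v$, and the order along $v$ when $a(v)=0$, can be computed on any good model which has $v$ as a divisor. We shall use this freely and write $\cL(G)$ for $\cL_X(G)$.

\section{The quantization theorem for tori}

\subsection{Toric charts}

Now let $K=\C(x_1,\dots,x_d)$ with the bracket given by $\la$. A \emph{chart} is an identification of $K$ with the function field of a torus $T$ under which $\om$ is translation invariant. The characters of $T$ are its \emph{monomials}. A \emph{toric model} of $T$ is a smooth projective toric compactification. It is a good model.

On a toric model the invariant vector fields form a frame of $E$. The connection $\n_T$ for which this frame is flat is defined globally, so it represents $\one$. If one toric model dominates another, the identity of $\n_T$ has the property which characterizes $c_{X'X}$. So the chart identifies $\hK$ with $K[[\h]]$ equipped with the Moyal product, independently of the toric model.

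Let $[f]_T\in\hK$ be the element corresponding to a monomial $f$. These elements multiply as in (\ref{qtorus}). Let $A_T$ be their span over $\C[[\h]]$. An element of $\mO(T)[[\h]]$ belongs to $A_T$ exactly when its order is bounded below along the boundary of a toric model. The units of $A_T$ are the elements $c\,[f]_T$ with $c\in\C[[\h]]^\times$.

Every divisor on a toric model is linearly equivalent to a divisor $B$ supported on the boundary. By (\ref{iota}), the module $\Hom(\one,\one(B))$ is spanned by the $\io\,[f]_T$, where $f$ runs over the monomials in $H^0(\mO(B))$. Therefore
\begin{equation}\label{Qtoric}
Q\ \text{ is the skew field of fractions of }A_T\,.
\end{equation}
With theorem \ref{thm:A}, this already proves theorem \ref{thm:B} with $\C((\h))$ in place of $\kk$. It remains to descend to $\kk$.

\begin{lem}\label{lem:div}
Let $T$ be a chart and $v$ an admissible divisor. Then exactly one of the following holds.
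\begin{enumerate}
\item All monomials are units at $v$, and $v$ is a divisor of $T$.
\item $a(v)=0$, and $v$ is a boundary divisor of a toric model of $T$.
\item There are a basis $x,y,z_1,\dots,z_{d-2}$ of the monomials with $\{x,z_j\}=0$, a number $c\in\C^\times$ and an integer $r\ge1$ such that $v$ is the divisor $x=c$ of the chart $T_r$ with coordinates $x$, $y_r=y/(x-c)^r$, $z_1,\dots,z_{d-2}$.
\end{enumerate}
\end{lem}
\begin{proof}
If all monomials are units at $v$, then $v$ has a center in $T$. An exceptional divisor over $T$ has $a(v)\ge2$, so we are in case (1).

Otherwise choose a basis of the monomials consisting of $y$, with $v(y)=r>0$, and of $d-1$ units at $v$. Then $v$ has a center $C$ on $\mathbb A^1\times(\C^\times)^{d-1}$, contained in the divisor $S=\{y=0\}$. If $C=S$ we are in case (2). If not, let $t_1,\dots,t_e$ be local equations of $C$ in $S$ at its generic point. The log discrepancy of $v$ for the snc divisor $\{yt_1\cdots t_e=0\}$ is $a(v)-\sum v(t_i)$, and it is nonnegative. Hence $a(v)=1$, $e=1$, $v(t_1)=1$, and this log discrepancy is zero. So $v$ is the monomial valuation with $v(y)=r$ and $v(t_1)=1$.

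Write $\om=d\log y\wedge\alpha+\om_0$, where $\alpha\ne0$ and $\om_0$ are invariant forms on the torus $S$. The residue of $\om$ along $v$ is the pullback of $r\alpha|_C$, and it vanishes because $v$ is admissible. So the hypersurface $C$ is a leaf of the invariant foliation $\alpha=0$. It is therefore a coset $\{x=c\}$ of a subtorus, where $x$ is a primitive monomial, and $\alpha$ is proportional to $d\log x$. Complete $x$ to a basis $x,z_1,\dots,z_{d-2}$ of the monomials of $S$, and take $t_1=x-c$. The Hamiltonian vector field of $x$ is proportional to $\partial/\partial y$. So $\{x,z_j\}=0$, and $x,y_r,z_j$ have the same matrix of brackets as $x,y,z_j$. We are in case (3).
\end{proof}

Let $w$ be an injective homomorphism from the group of monomials of $T$ to $\R$. The \emph{leading term} of a Laurent polynomial is its term of least weight. This notion is multiplicative, so it extends to $K$ and, by (\ref{Qtoric}), to $Q$.

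\begin{lem}\label{lem:corner}
Let $f'$ be a monomial of another chart $T'$. If the leading term of $f'$ is $c f$, where $c\in\C^\times$ and $f$ is a monomial of $T$, then the leading term of $[f']_{T'}$ is $c\,[f]_T$.
\end{lem}
\begin{proof}
Choose a small smooth cone containing $w$ in its interior. Let $V\cong\mathbb A^d$ be its affine toric variety, $p$ the fixed point, and $\mathfrak m$ the maximal ideal of $\mO_{V,p}$. If the cone is small enough, each coordinate of $T'$ is its leading term times an element of $1+\mathfrak m$. The forms $d\log x_i'$ then give a frame of $E^\vee$ near $p$, because their product is a nonzero multiple of $\om^n$. So $\n_{T'}$ is regular near $p$. All sections of $E$ vanish at $p$ as vector fields. Hence the Christoffel symbols of $\n_{T'}$ in the invariant frame of $T$, and all their $E$-derivatives, lie in $\mathfrak m$. By (F3), all compositions between the objects $\n_T$ and $\n_{T'}$ agree with the Moyal product up to operators with coefficients in $\mathfrak m$.

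Let $g:\n_T\to\n_{T'}$ be the canonical generic equivalence. By lemma \ref{lem:div}, every divisor of $V$ through $p$ lies on a toric model of $T$ and on a toric model of $T'$. So $g$ is regular and invertible at all these divisors, and therefore at $p$. In the chart $T$ we get
\[
[f']_{T'}=g^{-1}\star f'\star g\in c f\cdot(1+\mathfrak m[[\h]])\,.
\]
Expand at $p$ as a series in the monomials of $T$, with coefficients in $\C[[\h]]$. The expansion is $c\,[f]_T$ plus terms of higher weight. If $[f']_{T'}=b^{-1}a$ with $a,b\in A_T$, we conclude by comparing the leading terms in $b\,[f']_{T'}=a$.
\end{proof}

\subsection{Mutations}

Let $G$ be a system of multiplicities. A generic morphism $e:\one\to\cL(G)$ will be called a \emph{$T$-frame} if it is regular and invertible at all divisors of $T$, and $e^{\pm1}$ have finite orders along the boundary of some toric model of $T$.

On each toric model $\cL(G)$ is isomorphic to some $\one(B)$, and $\io$ provides a $T$-frame. Comparing with this frame on a common refinement, we see that any two $T$-frames differ by a unit of $A_T$. In particular, if $v$ is as in case (2) of lemma \ref{lem:div}, there is an integer $n_v$ such that
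\begin{equation}\label{newton}
\ord_v(e\,\alpha)=\ord_v(\alpha)+n_v\qquad\text{for all }\alpha\in A_T\,.
\end{equation}

\begin{lem}\label{lem:mut}
Let $x,y,z_j$ and $c$ be as in lemma \ref{lem:div}(3). Let $T'$ be the chart with coordinates $x$, $y'=y/(x-c)$, $z_j$. Every $\cL(G)$ has a $T$-frame which is also a $T'$-frame. Moreover,
\begin{equation}\label{mutation}
[x]_T=[x]_{T'}\,,\qquad [z_j]_T=[z_j]_{T'}\,,\qquad [y]_T=[xy']_{T'}-c\,[y']_{T'}\,.
\end{equation}
\end{lem}
\begin{proof}
Let $P$ and $P'$ be the toric models $(\PP^1)^d$ given by the coordinates of $T$ and $T'$. Let $\pi:X\to P$ be the blow-up of $\{x=c,\ y=0\}$ and $\{x=y=\infty\}$. Then $X$ is a log symplectic manifold, and $X\ge P'$. The divisor of $y$ on $X$ is the first exceptional divisor plus a divisor supported on the boundary. So every divisor on $X$ is linearly equivalent to a divisor $B$ supported on the boundary. The map $\io:\one\to\one(B)\cong\cL(G)$ is a frame for both charts.

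Let $f$ be $x$ or $z_j$. The divisor of $f$ on $X$ is supported on the boundary. Composing $\io$ with an isomorphism $\one(\dv f)\cong\one$, we get a lift of $f$ which is a frame of $\one$ for both charts. So $[f]_T$ and $[f]_{T'}$ are proportional. By lemma \ref{lem:corner} they are equal.

Let $B$ be the divisor $y=\infty$ on $P$. Then $\io\,[y]_T$ is a morphism $\one\to\one(B)$ over $P$. Since $H^1(X,\mO(\pi^*B))=0$, lemma \ref{lem:def}(4) extends it to a morphism $\one\to\one(\pi^*B)$ over $X$. Thus on $P'$ the element $[y]_T$ has at most simple poles along $x=\infty$ and $y'=\infty$, and no other poles. It is therefore a linear combination of $1$, $[x]_{T'}$, $[y']_{T'}$ and $[xy']_{T'}$.

Conjugation by $[x]_T$ multiplies $[y]_T$ by a scalar, which differs from $1$ because $\{x,y\}\ne0$. So the first two coefficients vanish. To find the other two, apply lemma \ref{lem:corner} to $y=xy'-cy'$ in the chart $T'$, once with $w(x)>0$ and once with $w(x)<0$.
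\end{proof}

\subsection{End of the proof of theorem \ref{thm:B}}

Let $T$ be the chart given by $x_1,\dots,x_d$. Let $A_\kk$ be the $\kk$-span of the elements $[f]_T$. Then $F_\la$ is the skew subfield of $Q$ generated by $A_\kk$, and $F^0_\la=F_\la\cap\hK$.

\begin{prop}\label{prop:rational}
Let $X$ be a good model which is $\ge$ a toric model of $T$, and let $e$ be a $T$-frame of $\cL(G)$. Then the $\C((\h))$-vector space $e^{-1}\Hom_X(0,G)[\h^{-1}]$ has a basis in $A_\kk$.
\end{prop}
\begin{proof}
Throughout the proof we invert $\h$. Regularity at the divisors of the toric model shows that our space lies in $A_T[\h^{-1}]=A_\kk\otimes_\kk\C((\h))$. It consists of those $\alpha$ for which $e\alpha$ is regular at every divisor $v$ of $X$. We show that each of these conditions is a system of linear equations with coefficients in $\kk$. We use the three cases of lemma \ref{lem:div}. In case (1) the condition is empty. In case (2) it restricts the set of monomials which occur in $\alpha$, by (\ref{newton}).

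In case (3) consider the charts $T=T_0,T_1,\dots,T_r$. Any two consecutive ones are related as in lemma \ref{lem:mut}. Let $e_r$ be a $T_r$-frame. The condition says that $e_r^{-1}e\,\alpha$ is regular along the divisor $x=c$ of $T_r$. By the first assertion of lemma \ref{lem:mut}, the element $e_r^{-1}e$ is a scalar times a product of elements of the form $[f]_{T_j}$.

Write $[x]$ for the common value of the $[x]_{T_j}$. Let $\mathcal R\subset\kk(x)^\times$ be the group generated by $\kk^\times$, by $x$, and by the polynomials $x-c\tau$, where $\tau$ is a Laurent monomial in the $t_{ij}$. Conjugation by any $[f]_{T_j}$ multiplies $[x]$ by such a $\tau$, and this substitution preserves $\mathcal R$. So it follows from (\ref{mutation}) that every $[x^ay_j^iz^l]_{T_j}$ has the form $[y_r^iz^l]_{T_r}\,P([x])$ with $P\in\mathcal R$. Write
\[
\alpha=\sum_{i,l}\,[y^iz^l]_T\;\alpha_{il}([x])\,,\qquad \alpha_{il}\in\C((\h))[x^{\pm1}]\,.
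\]
Then, up to a nonzero scalar,
\[
e_r^{-1}e\,\alpha=\sum_{i,l}\,[y_r^{i+i_0}z^{l+l_0}]_{T_r}\;(P_{il}\,\alpha_{il})([x])\,,
\]
where $i_0$, $l_0$ and the $P_{il}\in\mathcal R$ do not depend on $\alpha$. This element is regular along $x=c$ if and only if the $\h$-expansion of each $P_{il}\alpha_{il}$ lies in $\C[x]_{(x-c)}((\h))$.

Let $M_{il}\in\kk[x]$ be the denominator of $P_{il}$ in lowest terms, with powers of $x$ removed. Its roots lie in $c+\h\C[[\h]]$. Elements of $\C[x]_{(x-c)}((\h))$ can be evaluated at such points, together with all their derivatives. So the condition holds if and only if $M_{il}$ divides $\alpha_{il}$ for all $i$, $l$. This is a linear system over $\kk$.
\end{proof}

Let $\varphi\in\Aut(K,\la)$, and let $\sigma_\varphi$ be the automorphism of $(\hK,Q)$ constructed in subsection \ref{sub:end}. The functions $x_i'=\varphi(x_i)$ are the coordinates of a chart $T'$. By transport of structure,
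\[
\sigma_\varphi([x_i]_T)=[x_i']_{T'}\,.
\]
We have to show that these elements belong to $F_\la$.

Let $P'=\PP^d$ be the toric model of $T'$ with boundary hyperplanes $H_0$ at infinity and $H_i=\{x_i'=0\}$. By proposition \ref{prop:chain} there is a good model $X$ which is $\ge$ a toric model of $T$ and has a birational morphism to $P'$. Let $G$ be the pullback of $H_0$. We have $H^1(X^s,\mO(G_X))=H^1(P',\mO(1))=0$. So by lemma \ref{lem:def}(4)
\[
\Hom_X(0,G)=\Hom_{P'}(0,G)\,.
\]
This module has the basis $s_0=\io$, $s_i=\io\,[x_i']_{T'}$. For $0\le i\le d$, the line spanned by $s_i$ is cut out by the condition $\ord_{H_i}>0$.

Let $e$ be a $T$-frame of $\cL(G)$. Since $a(H_i)=0$, the divisor $H_i$ falls under case (2) of lemma \ref{lem:div} for the chart $T$. By (\ref{newton}), the condition $\ord_{H_i}(e\alpha)>0$ only restricts the monomials which occur in $\alpha$. Proposition \ref{prop:rational} now shows that $s_i$ is proportional to $e\,\alpha_i$ for some $\alpha_i\in A_\kk$. Hence
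\[
[x_i']_{T'}=s_0^{-1}s_i=\gamma_i\,\alpha_0^{-1}\alpha_i\,,\qquad\gamma_i\in\C((\h))\,.
\]
By lemma \ref{lem:corner} the leading coefficient of the left hand side is a complex number. The leading coefficient of $\alpha_0^{-1}\alpha_i$ lies in $\kk^\times$. So $\gamma_i\in\kk$.

Thus $\sigma_\varphi(F_\la)\subset F_\la$, and the same holds for $\varphi^{-1}$. By theorem \ref{thm:A}, the map $\varphi\mapsto\sigma_\varphi$ is a homomorphism, and $\sigma_\varphi$ preserves $F_\la\cap\hK$ and reduces to $\varphi$. This proves theorem \ref{thm:B}. $\Box$

\section{Concluding remarks}

For an integral matrix $\la$, theorem \ref{thm:B} holds over any field of characteristic zero. All our definitions are algebraic, so $\sigma$ commutes with automorphisms of $\C$. Suppose that $\varphi$ is defined over a subfield $k_0\subset\C$. The pairs $(a,b)$ of Laurent polynomials in $q^{1/2}$ and the $[x_j]$ with $b\,\sigma_\varphi([x_i])=a$ form a vector space stable under $\Aut(\C/k_0)$. Hence $\sigma_\varphi$ is defined over $k_0(q^{1/2})$. A general field is the union of its finitely generated subfields. Each of them embeds in $\C$, and the result does not depend on the embedding.

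The method needs a form which is nondegenerate and has only logarithmic poles. Nondegeneracy is used for Fedosov's construction and in proposition \ref{prop:sing}. For degenerate brackets on $T_X(-\log D)$, the formality theorem of \cite{CDH} is the natural substitute for the first, but we have no substitute for the second. Logarithmic poles make all our pairs log canonical, which is what allows the use of the minimal model program. The constant symplectic form on affine space has a pole of higher order at infinity. So we obtain nothing about the conjecture of \cite{BK} on the Weyl algebra.

It would also be interesting to describe the values of $q$ at which $\sigma_\varphi$ can be specialized. In particular, at roots of unity one would like to compute its action on the center.

\end{document}
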